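\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\theoremstyle{definition}
\newtheorem*{hyp}{Hypothesis$(\beta,h)$}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\D{\mathbb{D}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\1{\mathbf{1}}
\def\cE{\mathcal{E}}
\def\cD{\mathcal{D}}
\def\sH{\mathsf{H}}
\def\Ent{\operatorname{Ent}}
\def\Var{\operatorname{Var}}
\def\tent{t_{\mathrm{ent}}}
\def\eps{\varepsilon}

\title{Exponential convergence in entropy and hitting times\\ for reversible Markov processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a Markov process, reversible for a probability $\pi$, and let $\tent$ be the time it needs to halve the relative entropy of every initial law. Write $\tau_B$ for the exit time from $B$ and $\pi_A$ for $\pi$ conditioned on $A$, and put
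\[
\sH=\sup\{\E_{\pi_A}\tau_B:\ 0<\pi(B)\le 1/2,\ \pi(A)\ge\pi(B)^2\}.
\]
We prove that $\tent$ and $\sH$ agree up to universal factors. We also express the exact exponential rate of the entropy through the spectral gap and the exit times from small sets. For linear diffusions and birth--death processes we deduce an explicit criterion in terms of the scale function and the speed measure. Finally we characterize the birth--death processes that satisfy a modified logarithmic Sobolev inequality. The criterion is of Hardy type, with the law of conductances in series replaced by $C\mapsto c\log(1+C/c)$.
\end{abstract}

\section*{Introduction}

Let $(X_t;\,t\ge0)$ be a conservative Markov process with jointly measurable paths on a standard Borel space. We suppose that its semigroup $(P_t)$ is symmetric and strongly continuous on $L^2(\pi)$, where $\pi$ is a probability other than a point mass. Denote by $\cE$ its Dirichlet form and by $\lambda\ge 0$ its spectral gap. The norm and the scalar product of $L^2(\pi)$ are $\|\cdot\|$ and $(\cdot,\cdot)$. We write $a\lesssim b$ if $a\le Cb$ with a universal constant $C$, and $a\asymp b$ if $a\lesssim b\lesssim a$.

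For a probability density $f$ put $\Ent(f)=\int f\log f\,d\pi$, and define
\[
\eta(t)=\sup_{0<\Ent(f)<\infty}\frac{\Ent(P_tf)}{\Ent(f)},\qquad
\tent=\inf\{t:\eta(t)\le 1/2\}.
\]
The function $\eta$ is submultiplicative and at most $1$. So either $\eta\equiv1$, or $\tent<\infty$ and the process \emph{converges exponentially in entropy}: $\Ent(P_tf)\le Ce^{-ct}\Ent(f)$ for all $f$ and $t$, with some $c>0$. Our question is which processes have this property, and at what speed.

For the other standard modes of convergence, hitting times give the answer. Carmona and Klein \cite{CK} showed that a spectral gap produces exponential moments of hitting times. Loukianova, Loukianov and Song \cite{LLS} proved the converse for linear diffusions, with two-sided bounds in terms of the scale function and the speed measure; see \cite{CGZ,Ku} for more general processes. The total variation mixing time of a finite reversible chain is comparable to the largest mean hitting time of a large set \cite{Al,Ol,PS,GKOP}. The work closest to ours is that of Hermon and Peres \cite{HP}. For finite reversible chains they characterize by exit times the logarithmic Sobolev constant and the mixing times from the worst starting point, in $L^2$ and in entropy. Related results for diffusions are in \cite{CG}.

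None of these quantities determines $\tent$. Convergence in entropy follows from a logarithmic Sobolev inequality and also from uniform ergodicity, but the $M/M/\infty$ queue enjoys it without having either property. It implies a spectral gap, and the converse is false. To our knowledge no characterization of it by hitting times was available, and no explicit criterion even on the line.

Let $\D$ be the set of nonnegative dyadic rationals. For a Borel set $B$ put
\[
\tau_B=\inf\{t\in\D:\ X_t\notin B\}.
\]
This is the usual exit time for a jump process on a countable space, and for a continuous process when $B$ is closed. The use of $\D$ spares us any regularity assumption. Our main result (section~\ref{sec:main}, theorem~\ref{main}) is that, for every reversible process,
\[
\tent\asymp\sH:=\sup\{\E_{\pi_A}\tau_B:\ 0<\pi(B)\le 1/2,\ \pi(A)\ge\pi(B)^2\}.
\]
With the constraint $A=B$ the same supremum is of order $1/\lambda$. With no constraint on $A$ it is, for a finite chain, of the order of the mixing time. Entropy thus corresponds to one precise intermediate requirement: the process must leave $B$ quickly from all starting points outside a set of measure $\pi(B)^2$.

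In section~\ref{sec:line} we take a linear diffusion or a birth--death process, with scale function $S$ and speed measure $\pi$. Let $a$ be a median of $\pi$, let $M^+(z)=\pi(]z,\infty[)$ and $M^-(z)=\pi(]-\infty,z[)$, and put
\begin{equation}\label{defD}
D^\pm=\sup_{0<s\le1/2}\ \int_{\{\pm(z-a)>0,\ s^2\le M^\pm(z)\le s\}}M^\pm(z)\,dS(z).
\end{equation}
Then (theorem~\ref{line})
\[
\tent\asymp D^+\vee D^-.
\]
This is the entropic counterpart of the criterion of \cite{LLS}.

Section~\ref{sec:mlsi} deals with the stricter property $\eta(t)\le e^{-\alpha t}$, which is the modified logarithmic Sobolev inequality \cite{BT}. For diffusions it is the ordinary logarithmic Sobolev inequality, characterized on the line by Bobkov and G\"otze \cite{BG}. For birth--death processes there are explicit criteria for the Poincar\'e and logarithmic Sobolev inequalities and for uniform ergodicity \cite{Mi,Mao,Ch}. For the modified inequality we know only of sufficient conditions, such as those of \cite{CDP}. Consider a birth--death process on $\N$ with conductances $c_n$ and tails $p_n=\pi([n,\infty[)$, where $0$ is a median. We show (theorem~\ref{mlsi}) that the inequality holds if and only if
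\[
\inf_{n\ge1}\frac{C_n}{p_n\log(1/p_n)}>0,\qquad\text{where}\quad C_0=1,\quad C_{n+1}=c_n\log\Big(1+\frac{C_n}{c_n}\Big).
\]
The theorem also gives the best constant up to universal factors.

The last section replaces comparison by an identity (theorem~\ref{rate}):
\[
-\lim_{t\to\infty}\frac1t\log\eta(t)=\min(2\lambda,\vartheta),
\]
where $\vartheta$ is an exit rate from small sets, weighted by the logarithms of their measures.

Several tools are borrowed. The idea of building a trapping set from the maximal inequality of Stein and Rota \cite{St,Ro} comes from \cite{BHP,HP}. The reversed martingale of lemma~\ref{trap} is classical, see for instance \cite{FJ}. The slicing of functions in lemma~\ref{gap} and in section~\ref{sec:mlsi} follows Maz'ya's method, as presented in \cite{BCLS}. We have not tried to optimize the constants.

\section{Entropy and mean exit times}\label{sec:main}

This section is devoted to the following result. Both sides may be infinite.

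\begin{theo}\label{main}
There is a universal constant $C$ such that
\[
\frac{\sH}{90}\le\tent\le C\,\sH .
\]
\end{theo}

We use two elementary facts throughout. First, taking $f=1+\eps g$ with $g$ bounded and centered, and letting $\eps\to0$, we get
\begin{equation}\label{linear}
\eta(t)\ge e^{-2\lambda t}.
\end{equation}
Second, for fixed $0\le s\le t$ with $t>0$,
\begin{equation}\label{stay}
\P_\pi(\tau_B\ge t,\ X_s\notin B)=0 .
\end{equation}
Indeed, if dyadic times $s_n<t$ tend to $s$, this probability is at most $(\1_B,P_{|s-s_n|}\1_{B^c})$, which tends to $0$. We also put $\varphi(z)=z\log z-z+1\ge0$, so that $\Ent(f)=\int\varphi(f)\,d\pi$.

\subsection{Exit times}

We begin with the lower bound.

\begin{prop}\label{lower}
$\sH\le 90\,\tent$.
\end{prop}

\begin{proof}
Let $\eta(t)\le1/2$ and let $A,B$ be as in the definition of $\sH$. By \eqref{linear}, $e^{-\lambda t}\le2^{-1/2}$. If $g$ vanishes outside $B$, then $\pi(g)^2\le\|g\|^2/2$, so
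\[
0\le(g,P_tg)\le\pi(g)^2+e^{-\lambda t}\big(\|g\|^2-\pi(g)^2\big)\le\kappa_0\|g\|^2,\qquad\kappa_0=\tfrac12(1+2^{-1/2}).
\]
Hence the event $G=\{X_0,X_t,\dots,X_{kt}\in B\}$ satisfies $Q:=\P_\pi(G)\le\pi(B)\kappa_0^k$.

Let $f=P_{kt}\1_A/\pi(A)$, and let $p$ be the probability of $G$ under the initial law $f\pi$. By \eqref{stay} and the Markov property, $\P_{\pi_A}(\tau_B>2kt)\le p$. Moreover
\[
\Ent(f)\le2^{-k}\log\frac1{\pi(A)}\le2^{1-k}\log\frac1{\pi(B)}.
\]
Suppose that $p>e\sqrt Q$. Then $Q>0$, and Jensen's inequality on $G$ gives
\[
\Ent(f)\ge Q\,\varphi(p/Q)\ge p\Big(\log\frac pQ-1\Big)\ge\frac p2\log\frac1Q\ge\frac p2\log\frac1{\pi(B)} .
\]
So in all cases $p\le e\kappa_0^{k/2}+2^{2-k}$. Therefore
\[
\E_{\pi_A}\tau_B\le2t\sum_{k\ge0}\big(e\kappa_0^{k/2}+2^{2-k}\big)\le90\,t.\qedhere
\]
\end{proof}

For the upper bound we work under a condition that involves only the sets of measure at most $\beta$. Let $0<\beta\le1/2$ and $0<h<\infty$.

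\begin{hyp}
For every $B$ with $\pi(B)\le\beta$, one has $\pi\{x:\E_x\tau_B>h\}\le\pi(B)^2$.
\end{hyp}

Hypothesis$(1/2,h)$ holds for every $h\ge\sH$: otherwise the set $A=\{x:\E_x\tau_B>h\}$ would contradict the definition of $\sH$. For $t>0$ introduce
\begin{equation}\label{defTheta}
\Theta_\beta(t)=\sup\Big\{\P_{\pi_A}(\tau_B\ge t)\,\frac{\log\pi(B)}{\log\pi(A)}:\ 0<\pi(A)\le\pi(B)\le\beta\Big\},
\end{equation}
with $\sup\emptyset=0$.

\begin{lem}\label{iterate}
Assume Hypothesis$(\beta,h)$, and let $0<\pi(B)\le\beta$. Then
\[
\pi\{x:\E_x\tau_B>kh\}\le\pi(B)^{2^k},\qquad k=0,1,2,\dots
\]
If $\pi(A)=\pi(B)^\xi$ with $\xi\ge1$, then $\E_{\pi_A}\tau_B\le3\xi h$. In particular $\Theta_\beta(t)\le3h/t$.
\end{lem}

\begin{proof}
Put $B_0=B$ and $B_{j+1}=\{x:\E_x\tau_{B_j}>h\}\subset B_j$. By the hypothesis, $\pi(B_j)\le\pi(B)^{2^j}$. Let $\sigma_n$ be the first time in $2^{-n}\N$ at which $X$ is outside $B_{j+1}$. The Markov property at this discrete stopping time gives, for $N>0$,
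\[
\E_x(\tau_{B_j}\wedge N)\le\E_x(\sigma_n\wedge N)+h .
\]
Since $\sigma_n\downarrow\tau_{B_{j+1}}$, we get $\E_x\tau_{B_j}\le\E_x\tau_{B_{j+1}}+h$ for all $x$. So $\E_x\tau_B\le kh$ outside $B_k$, which is the first assertion. It follows that
\[
\E_{\pi_A}\tau_B\le h\sum_{k\ge0}\min\big(1,\pi(B)^{2^k-\xi}\big).
\]
At most $\xi+1$ indices satisfy $2^k<\xi+1$, and the remaining terms add up to at most $1$. The sum is thus at most $3\xi$. The bound on $\Theta_\beta$ is Markov's inequality.
\end{proof}

The next lemma is of a standard kind. We prove it because of our definition of $\tau_B$.

\begin{lem}\label{gap}
Hypothesis$(1/2,h)$ implies $1/\lambda\le144h$.
\end{lem}

\begin{proof}
Let $g$ belong to the domain of $\cE$ and vanish outside $B$, with $\pi(B)\le1/2$. Take $\delta=2^{-n}$, $\eps>0$ and $Q=e^{-\eps\delta}\1_BP_\delta\1_B$. By the Cauchy--Schwarz inequality,
\[
\pi(g)^2\le\delta^{-1}\big(g,(I-Q)g\big)\cdot\delta\sum_{k\ge0}(\1_B,Q^k\1_B).
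\]
As $n\to\infty$, the first factor tends to $\cE(g,g)+\eps\|g\|^2$ and the second to $\E_\pi\int_0^{\tau_B}e^{-\eps s}ds$. Let $\eps\to0$ and use lemma~\ref{iterate} with $A=B$. We get
\begin{equation}\label{FK}
\pi(g)^2\le3h\,\pi(B)\,\cE(g,g).
\end{equation}

Now let $g\ge0$ with $\pi(g>0)\le1/2$. For $k\in\Z$ put $g_k=(g-2^k)_+\wedge2^k$ and $a_k=4^k\pi(g>2^k)$. Applied to $g_k$, inequality \eqref{FK} gives $a_{k+1}^2\le48h\,a_k\,\cE(g_k,g_k)$. Since $\sum\cE(g_k,g_k)\le\cE(g,g)$ and $\sum a_k<\infty$, the Cauchy--Schwarz inequality yields $\sum a_k\le48h\,\cE(g,g)$. Thus
\[
\|g\|^2\le3\sum a_k\le144h\,\cE(g,g).
\]
It remains to apply this to $(f-c)_+$ and $(f-c)_-$, where $c$ is a median of $f$.
\end{proof}

\subsection{Large values of the density}

The next lemma says that a density can remain large only through paths that have never left a certain small set.

\begin{lem}\label{trap}
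Let $g\ge0$ be bounded, let $u,t>0$, and put $B=\{x:\sup_{s\in\D}P_sg(x)>u\}$. Then
\[
\int(P_tg-u)_+\,d\pi\le\int g(x)\,\P_x(\tau_B\ge t)\,d\pi(x),
\]
and, for every $p>1$,
\[
\pi(B)\le\Big(\frac p{p-1}\Big)^pu^{-p}\int g^p\,d\pi .
\]
\end{lem}

\begin{proof}
We work under $\P_\pi$. Let $\mathcal G_s=\sigma(X_r,\,r\ge s)$. By reversibility,
\[
Y_s:=P_sg(X_s)=\E_\pi[g(X_0)\mid\mathcal G_s].
\]
Put $\Gamma=\{Y_t>u\}$ and $Z=\{Y_s\le u\text{ for some }s\in\D\cap[0,t[\,\}$. Take a finite set $F\subset\D\cap[0,t[$. For $s\in F$, let $Z_s$ be the event that $s$ is the \emph{last} element of $F$ with $Y_s\le u$. Then $\Gamma\cap Z_s\in\mathcal G_s$, so
\[
\E_\pi[g(X_0)-u;\,\Gamma\cap Z_s]=\E_\pi[Y_s-u;\,\Gamma\cap Z_s]\le0 .
\]
Summing over $s$ and letting $F$ increase, we get $\E_\pi[g(X_0)-u;\,\Gamma\cap Z]\le0$. If $X_s\notin B$ and $s\in\D$, then $Y_s\le u$. Hence $Z^c\subset\{\tau_B\ge t\}$, and
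\[
\int(P_tg-u)_+\,d\pi=\E_\pi[g(X_0)-u;\,\Gamma]\le\E_\pi[g(X_0);\,\tau_B\ge t].
\]

For the second assertion, note that $P_{2s}g(X_0)=\E_\pi[Y_s\mid X_0]$. The inequalities of Jensen and Doob bound the $L^p$ norm of $\sup_{s\in\D}P_sg$ by $\frac p{p-1}\|g\|_p$. This is Rota's proof of Stein's inequality.
\end{proof}

For a function $r\ge0$ define
\[
\Psi(r)=\int r\log(e+r)\,d\pi\ \ge\ \pi(r).
\]
The main step of the proof is that $P_t$ contracts $\Psi$, provided a bounded part is discarded. It is essential that the estimate has no additive error, however small $\pi(r)$ may be.

\begin{prop}\label{onestep}
Suppose that $\Theta_\beta(t)\le\theta$, where $0<\theta\le1/2$. There is $K\ge1$, depending only on $\beta$ and $\theta$, such that for every $r\ge0$ with $\pi(r)\le1$,
\[
\Psi\big((P_tr-K)_+\big)\le110\,\theta\log(1/\theta)\,\Psi(r).
\]
\end{prop}

\begin{proof}
Put $N=1/\theta$. Choose $u_0\ge e$ such that
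\[
(2N+1)^2u^{-1/2}\le\min(\beta,u^{-1/3})\qquad\text{for all }u\ge u_0 .
\]
Fix $u\ge u_0$ and let $g=r\1_{\{u<r\le u^N\}}$. Let $B$ be the set of lemma~\ref{trap} and $b=\pi(B)$. Take $p=1+1/(2N)$ in that lemma. Since $g^{p-1}\le u^{1/2}$,
\[
b\le(2N+1)^2u^{-1/2}\pi(g),\qquad\text{so}\qquad b\le\min\big(\beta,\ u^{-1/3},\ \pi(g)\big).
\]

Put $q(x)=\P_x(\tau_B\ge t)$, which vanishes outside $B$. We claim that
\begin{equation}\label{gq}
\int gq\,d\pi\le\frac{19\,\theta}{\log u}\int g\log g\,d\pi .
\end{equation}
We may assume $b>0$. Taking $A=\{q>\xi\theta\}$ in \eqref{defTheta} shows that $\pi(q>\xi\theta)\le b^\xi$ for $\xi\ge1$. Put
\[
\ell=\log\frac1b\ge\frac13\log u,\qquad y=\frac\ell2\Big(\frac q\theta-1\Big)_+ .
\]
Then $\pi(y>s)\le be^{-2s}$ for $s\ge0$, and so $\int_{\{y>0\}}e^y\,d\pi\le2b\le2\pi(g)$. Now $q\le\theta+2\theta y/\ell$. Also $gy\le g\log g+e^y\1_{\{y>0\}}$, by Young's inequality. Therefore
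\[
\int gq\,d\pi\le\theta\pi(g)+\frac{6\theta}{\log u}\Big(\int g\log g\,d\pi+2\pi(g)\Big).
\]
Since $\log g\ge\log u\ge1$ wherever $g>0$, this proves \eqref{gq}.

Let $F(w)=\int(P_tr-w)_+\,d\pi$. As $r\le u+g+r\1_{\{r>u^N\}}$, lemma~\ref{trap} and \eqref{gq} give, for all $u\ge u_0$,
\[
F(2u)\le19\,\theta\int_{\{u<r\le u^N\}}r\,\frac{\log r}{\log u}\,d\pi+\int_{\{r>u^N\}}r\,d\pi .
\]
Put $K=2u_0$. We use this bound once at $u=u_0$, and once integrated against $du/u$. In the first term, $\log u$ then ranges over a subset of $[N^{-1}\log r,\log r]$. We obtain
\[
F(K)\log u_0\le20\,\theta\,\Psi(r),\qquad
\int_K^\infty F(w)\frac{dw}w\le(19\,\theta\log N+\theta)\,\Psi(r).
\]
Finally, for $z\ge K$,
\begin{align*}
(z-K)\log(e+z-K)&\le(z-K)\log K+z\log\frac zK\\
&=(z-K)(1+\log K)+\int_K^\infty(z-w)_+\frac{dw}w .
\end{align*}
Since $1+\log K\le3\log u_0$, we conclude that
\[
\Psi\big((P_tr-K)_+\big)\le(61\,\theta+19\,\theta\log N)\,\Psi(r)\le110\,\theta\log N\,\Psi(r).\qedhere
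\]
\end{proof}

\subsection{Contraction of the entropy}

We now iterate proposition~\ref{onestep}, and let the spectral gap act on the bounded parts that were discarded.

\begin{prop}\label{contract}
Suppose that $\Theta_\beta(t)\le\theta$, where $0<\theta\le1/2$. Put
\[
\eps=110\,\theta\log(1/\theta),\qquad\kappa=\max(e^{-2\lambda t},\eps).
\]
There is $C_{\beta,\theta}$, depending only on $\beta$ and $\theta$, such that
\[
\eta(nt)\le C_{\beta,\theta}\,(n+1)^2\kappa^n,\qquad n\ge0 .
\]
\end{prop}

\begin{proof}
Let $f$ be a probability density of finite entropy. Define
\begin{gather*}
r_0=(f-2)_+,\qquad v_0=f\wedge2,\\
r_{n+1}=(P_tr_n-K)_+,\qquad v_{n+1}=P_tv_n+(P_tr_n)\wedge K .
\end{gather*}
Then $P_{nt}f=v_n+r_n$. Both terms are nonnegative, $v_n$ is bounded, and $\pi(r_n)\le1$.

Recall that $\varphi(1+y)\asymp\min\big(y^2,|y|\log(e+|y|)\big)$ for $y\ge-1$. This has two consequences. The first is
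\[
\Psi(r_0)+\|v_0-1\|^2\lesssim\Ent(f).
\]
The second is that $\varphi(v+r)\lesssim(v-1)^2+r\log(e+r)$ for all $v,r\ge0$. Put $\sigma_n=\|v_n-\pi(v_n)\|$. Since $(1-\pi(v_n))^2=\pi(r_n)^2\le\Psi(r_n)$, we deduce
\begin{equation}\label{split}
\Ent(P_{nt}f)\lesssim\sigma_n^2+\Psi(r_n).
\end{equation}

By proposition~\ref{onestep}, $\Psi(r_n)\lesssim\eps^n\Ent(f)$. Moreover $\|(P_tr_n)\wedge K\|^2\le K\pi(r_n)\le K\Psi(r_n)$, so
\[
\sigma_{n+1}\le e^{-\lambda t}\sigma_n+\sqrt{K\Psi(r_n)} .
\]
It follows that $\sigma_n\lesssim\big(\kappa^{n/2}+n\kappa^{(n-1)/2}\big)\sqrt{K\Ent(f)}$. Insert these bounds in \eqref{split} and use $\kappa^{-1}\le\eps^{-1}$.
\end{proof}

\begin{cor}\label{upper}
Under Hypothesis$(\beta,h)$, one has $\tent\le C_\beta\,(h+1/\lambda)$, where $C_\beta$ depends only on $\beta$.
\end{cor}

\begin{proof}
We may assume $\lambda>0$. Fix a universal $\theta\le1/2$ with $110\,\theta\log(1/\theta)\le1/2$, and take $t=\max(3h/\theta,1/\lambda)$. By lemma~\ref{iterate}, $\Theta_\beta(t)\le\theta$. So proposition~\ref{contract} applies, with $\kappa\le1/2$. Hence $\eta(nt)\le1/2$ for some $n$ depending only on $\beta$.
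\end{proof}

If $\sH<\infty$, Hypothesis$(1/2,h)$ holds for all $h>\sH$. Lemma~\ref{gap} and corollary~\ref{upper} then give $\tent\lesssim\sH$. Together with proposition~\ref{lower}, this proves theorem~\ref{main}.

\section{Linear diffusions and birth--death processes}\label{sec:line}

In this section $X$ is one of the following two processes.
\begin{itemize}
\item A regular, conservative, positively recurrent diffusion on $\R$, as in \cite{LLS}. The scale function $S$ is normalized so that the speed measure is the probability $\pi$.
\item An irreducible, non-explosive, positively recurrent birth--death process on an interval of $\Z$. We write $c_n$ for the product of $\pi(\{n\})$ and the birth rate at $n$. The function $S$ is continuous, and affine on $[n,n+1]$ with increment $1/c_n$.
\end{itemize}
Let $a$ be a median of $\pi$ in the state space, and let $T_y$ be the usual hitting time of $y$. We need two known facts, see \cite{LLS} for diffusions and \cite{Mi,Ch} for birth--death processes. The first is Kac's formula: for states $y\le x$,
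\begin{equation}\label{kac}
\E_xT_y=\int_y^xM^+(z)\,dS(z).
\end{equation}
The second is Hardy's inequality:
\begin{equation}\label{hardy}
\|g-g(a)\|^2\le4(B^+\vee B^-)\,\cE(g,g),\qquad B^\pm=\sup_{\pm(x-a)\ge0}M^\pm(x)\,|S(x)-S(a)| .
\end{equation}

Recall the definition \eqref{defD} of $D^\pm$, and put $D=D^+\vee D^-$.

\begin{theo}\label{line}
One has $\tent\asymp D$. In particular, $X$ converges exponentially in entropy if and only if $D^+$ and $D^-$ are finite.
\end{theo}

We call \emph{block} an interval $[s^2,s]$ with $0<s\le1/2$. The arguments on the two sides of $a$ are symmetric, and we write them on the right.

\begin{lem}\label{BD}
$D\le\sH$ and $1/\lambda\le8D$.
\end{lem}

\begin{proof}
Fix $s\le1/2$, and suppose that the interval $\{z>a:s^2\le M^+(z)\le s\}$ has endpoints $y<x$. These are states. Take $B=\,]y,\infty[$ and $A=[x,\infty[$. Then $\pi(B)\le s$ and $\pi(A)\ge s^2$. Starting from $A$, the process cannot leave $B$ before $T_y$. So $\sH\ge\E_xT_y$, and \eqref{kac} gives $\sH\ge D^+$.

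Next let $x>a$ with $s=M^+(x)>0$. Write
\[
s\,(S(x)-S(a))=\int_a^x\frac s{M^+}\,M^+dS .
\]
Split the integral according to $s^{2^{-j}}\le M^+<s^{2^{-j-1}}$, for $j\ge0$. As $M^+\le1/2$ on $]a,x[$, the values of $M^+$ on each piece lie in a block, and only the indices $j\le\log_2\log_2(1/s)$ occur. The ratio $s/M^+$ is at most $1$ for $j=0$, and at most $\sqrt s$ for $j\ge1$. Since $\sqrt s\,\log_2\log_2(1/s)\le1$, we get $B^+\le2D^+$. Now use \eqref{hardy}.
\end{proof}

\begin{lem}\label{sets}
If $D<\infty$, Hypothesis$(1/8,7D)$ holds.
\end{lem}

\begin{proof}
Let $0<b=\pi(B)\le1/8$. The points $x$ with $\pi([x,\infty[)<b^2/2$ or $\pi(]-\infty,x])<b^2/2$ form a set of measure at most $b^2$. So it suffices to prove that $\E_x\tau_B\le7D$ for almost every $x\ge a$ such that $s:=\pi([x,\infty[)\ge b^2/2$.

Let $y$ be the largest state such that $y\le x$ and $\pi([y,x])\ge2b$. Then $\pi([y,x]\setminus B)>0$. We claim that $\tau_B\le T_y$ holds $\P_x$-almost surely, for almost every such $x$. This is clear for a birth--death process. For a diffusion, the local time at each $z\in[y,x]$ is almost surely positive at all times after $T_y$. By the occupation formula, the process has spent a positive time outside $B$ at all those times. On the other hand, \eqref{stay} and Fubini's theorem show that it spends no time outside $B$ before $\tau_B$. The claim follows.

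It remains to bound \eqref{kac}. For $y<z<x$ we have $\pi([z,x])<2b$. If moreover $z>a$, then
\[
s\le M^+(z)\le\min(s+2b,\tfrac12)\le\sigma:=\min(4\sqrt s,\tfrac12).
\]
Since $\sigma^8\le s$, three blocks cover this range, and these $z$ contribute at most $3D^+$. If $z<a$, then $\frac14\le\frac12-2b\le M^-(z)\le\frac12$. So $M^+(z)\le4M^-(z)$, and these $z$ contribute at most $4D^-$.
\end{proof}

Proposition~\ref{lower} and lemma~\ref{BD} give $D\lesssim\tent$. Corollary~\ref{upper} and lemmas~\ref{BD} and~\ref{sets} give $\tent\lesssim D$. Theorem~\ref{line} is proved.

\begin{rem}
Let $\nu$ be the image of the measure $M^\pm dS$, taken on both sides of $a$, under the map $z\mapsto\log(1/M^\pm(z))$. The known criteria \cite{LLS,BG,Mi,Mao} and theorem~\ref{line} can all be read on $\nu$:
\[
\begin{array}{lcl}
\text{spectral gap}&\iff&\sup_r\nu([r,r+1])<\infty,\\
\text{exponential convergence in entropy}&\iff&\sup_r\nu([r,2r])<\infty,\\
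\text{logarithmic Sobolev inequality}&\iff&\sup_r r\,\nu([r,r+1])<\infty,\\
\text{uniform ergodicity}&\iff&\nu([0,\infty[)<\infty .
\end{array}
\]
\end{rem}

Peres and Tetali conjectured that contraction in the Wasserstein distance $W_1$ implies a modified logarithmic Sobolev inequality. M\"unch \cite{Mu} disproved this; see also \cite{CMS}. Theorem~\ref{line} shows that no prefactor can rescue the conjecture.

\begin{cor}
There is a birth--death process on $\N$ such that $W_1(P_t(x,\cdot),P_t(y,\cdot))\le e^{-t}|x-y|$ for all $x,y,t$, while $\eta\equiv1$.
\end{cor}

\begin{proof}
Let $n_k=k!$ for $k\ge2$. Take the death rates $2n$ and the birth rates $b_n=1$, except that $b_{n_k}=\exp(-n_{k+1}^2)$. Since $2+b_n-b_{n+1}\ge1$, the monotone coupling gives the contraction.

Write $\pi_n=\pi(\{n\})$ and $p_n=\pi([n,\infty[)$. Then $\pi_{n+1}\le\pi_n/2$, so $0$ is a median and $\pi_n\le p_n\le2\pi_n$. For $n_k<n\le n_{k+1}$,
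\[
\log\frac1{p_{n_k+1}}\ge n_{k+1}^2,\qquad0\le\log\frac{p_{n_k+1}}{p_n}\le\log2+n_{k+1}\log(2n_{k+1}).
\]
For large $k$ these $p_n$ therefore lie in one block. As $c_{n-1}=2n\pi_n$, we get $D^+\ge\sum_{n_k<n\le n_{k+1}}1/(2n)$, which tends to infinity with $k$.
\end{proof}

\section{Modified logarithmic Sobolev inequality}\label{sec:mlsi}

Here $X$ is a birth--death process as in section~\ref{sec:line}, translated so that $a=0$. For $x,y>0$ put
\[
d(x,y)=(x-y)\log(x/y),\qquad\psi(x,y)=x\log(x/y)-x+y .
\]
For a positive function $f$ let $\cD(f)=\sum_nc_n\,d(f_{n+1},f_n)$ and $\Ent(f)=\int f\log(f/\pi(f))\,d\pi$. Denote by $\alpha_0\ge0$ the largest constant such that
\[
\alpha_0\Ent(f)\le\cD(f)
\]
for all $f$ bounded away from $0$ and $\infty$. This is the modified logarithmic Sobolev constant \cite{BT,CDP}. It can be much smaller than $1/\tent$, already on three points; see \cite{CCGP} for separations of this kind. It therefore needs a criterion of its own.

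Let $p_n=\pi([n,\infty[)$ for $n>0$ and $p_n=\pi(]-\infty,n])$ for $n<0$. For $\alpha>0$ define $C_n=C_n(\alpha)$ by $C_0=\alpha$ and
\[
C_{n+1}=c_n\log\Big(1+\frac{C_n}{c_n}\Big)\quad(n\ge0),\qquad
C_{n-1}=c_{n-1}\log\Big(1+\frac{C_n}{c_{n-1}}\Big)\quad(n\le0).
\]
Finally put
\[
\alpha_*=\sup\{\alpha>0:\ C_n(\alpha)\ge\alpha\,p_n\log(1/p_n)\text{ for all states }n\ne0\},
\]
with $\sup\emptyset=0$.

\begin{theo}\label{mlsi}
One has $\alpha_0\asymp\alpha_*$. Moreover, $\alpha_0>0$ if and only if
\[
\inf_{n\ne0}\frac{C_n(1)}{p_n\log(1/p_n)}>0 .
\]
\end{theo}

We again write the arguments for $n>0$. We shall use the elementary inequalities
\begin{gather}
4(\sqrt x-\sqrt y)^2\le d(x,y)\le\big(4+|\log(x/y)|\big)(\sqrt x-\sqrt y)^2,\label{el1}\\
\psi(x,y)\le d(x,y)\quad\text{for all }x,y,\qquad d(x,y)\le2\psi(x,y)\quad\text{for }x\ge y.\label{el2}
\end{gather}
The first line is $2\le s\coth(s/2)\le2+s$, with $s=\frac12|\log(x/y)|$. For the second, note that $d(x,y)=\psi(x,y)+\psi(y,x)$. When $x\ge y$, the two terms equal $\int_y^x(x-z)\,dz/z$ and $\int_y^x(z-y)\,dz/z$, and the first is the larger.

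\subsection{The series law}

\begin{lem}\label{series}
For $n\ge1$ and $h_n>0$,
\[
C_n(\alpha)\,h_n=\min_{h_0,\dots,h_{n-1}>0}\Big(\alpha h_0+\sum_{j<n}c_j\,\psi(h_{j+1},h_j)\Big),
\]
and the minimizing sequence is increasing.
\end{lem}

\begin{proof}
The function $y\mapsto Cy+c\,\psi(x,y)$ attains its minimum at $y=cx/(c+C)<x$, and the minimum equals $xc\log(1+C/c)$. Minimize successively in $h_0,h_1,\dots,h_{n-1}$.
\end{proof}

\begin{prop}\label{nec}
If $0<\alpha\le\alpha_0/8$, then $C_n(\alpha)\ge\alpha\,p_n\log(1/p_n)$ for all $n\ne0$.
\end{prop}

\begin{proof}
Let $h$ be the minimizer of lemma~\ref{series} with $h_n=1$, extended by $h_0$ on the left and by $1$ on the right. Use the inequality $\Ent(h)\ge\pi(hg)-\pi(h)\log\pi(e^g)$ with $g=\log(1/p_n)\1_{[n,\infty[}$. It gives
\[
p_n\log(1/p_n)\le\cD(h)/\alpha_0+\pi(h)\log2 .
\]
By linearization, $\Var\le2\cE/\alpha_0$ on bounded functions. The function $w=\sqrt h-\sqrt{h_0}$ vanishes on a set of measure at least $1/2$. So \eqref{el1} yields $\|w\|^2\le2\Var(w)\le\cD(h)/\alpha_0$. Since $\pi(h)\le\frac43h_0+4\|w\|^2$, we obtain, using \eqref{el2},
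\[
p_n\log(1/p_n)\le h_0+\frac4{\alpha_0}\cD(h)\le h_0+\frac8{\alpha_0}\sum_{j<n}c_j\,\psi(h_{j+1},h_j)\le\frac{C_n(\alpha)}\alpha .\qedhere
\]
\end{proof}

\subsection{From sets to functions}

\begin{prop}\label{suf}
Let $0<\delta\le1$, and suppose that $C_n(\alpha)\ge\delta\alpha\,p_n\log(1/p_n)$ for all $n\ne0$. Then $\alpha_0\ge c_\delta\,\alpha$, where $c_\delta>0$ depends only on $\delta$.
\end{prop}

\begin{proof}
In this proof the implicit constants may depend on $\delta$.

\emph{An inequality for sets.} Let $A$ be a nonempty set of positive states. Put $q=\pi(A)$, $\ell=\log(1/q)$ and $\eps=\delta q/8$. Let $w$ take values in $[0,1]$, with $w_0=0$ and $w=1$ on $A$. For $n=\min A$ we have $q\le p_n\le1/2$, hence $q\ell\le2p_n\log(1/p_n)$. Lemma~\ref{series} and \eqref{el2}, applied to $h=\eps+w$, give
\[
\delta\alpha q\ell/2\le\alpha\eps+\cD(\eps+w).
\]
Since $\ell\ge1/2$, it follows that
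\begin{equation}\label{weak}
\alpha\,q\,\ell\lesssim\cD(\eps+w).
\end{equation}
Note also that, by \eqref{el1},
\begin{equation}\label{floor}
d(\eps+s,\eps+s')\lesssim\ell\,(\sqrt s-\sqrt{s'})^2,\qquad s,s'\in[0,1].
\end{equation}

\emph{Hardy's inequality.} Let $R_j=S(j)-S(0)$. Take $A=[n,\infty[$ and $w_j=(R_j/R_n)^2$ for $0\le j\le n$, extended by constants. Then \eqref{weak} and \eqref{floor} give $p_nR_n\lesssim1/\alpha$. By \eqref{hardy} and \eqref{el1}, for every $f$ bounded away from $0$ and $\infty$,
\begin{equation}\label{bulk}
\|\sqrt f-\sqrt{f_0}\|^2\lesssim\cD(f)/\alpha .
\end{equation}

\emph{One level.} By homogeneity, assume that $\max(f_0,\pi(f))=1$. Put $u=f\vee1$, so that $u_0=1$ and $\cD(u)\le\cD(f)$. Fix an integer $k\ge1$, and let $N=e^k$ and $A=\{n>0:f_n\ge N\}$. Suppose that $A$ is nonempty. Then $q\le e^{-k}$, so $\ell\ge k$. We shall apply \eqref{weak} to
\[
w=\Big(\frac{u\wedge N-1}{N-1}\Big)^3 .
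\]
Consider an edge on which $u$ takes the values $x\ge y$. It contributes nothing to $\cD(\eps+w)$ if $y\ge N$. Otherwise put
\[
x'=x\wedge N,\qquad v=\frac{x'-1}{N-1},\qquad v'=\frac{y-1}{N-1},
\]
so that $v\le x'/N\le1$ and $v-v'\le2(x'-y)/N$. We claim that
\begin{equation}\label{edge}
d(\eps+v^3,\eps+v'^3)\lesssim\frac\ell k\,\frac{x'}{N^2}\,d(x',y).
\end{equation}

Suppose first that $y\ge2$. The function $(z-1)/z^2$ decreases on $[2,\infty[$, so $v/v'\le(x'/y)^2$. The left side of \eqref{edge} is then at most
\[
3v^2(v-v')\cdot6\log\frac{x'}y\le36\,\frac{x'}{N^2}\,d(x',y).
\]
Suppose now that $y<2$. By \eqref{floor}, the left side of \eqref{edge} is
\[
\lesssim\ell\,v\,(v-v')^2\lesssim\ell\,\frac{x'}{N^2}\,\frac{(x'-y)^2}N .
\]
By concavity of the logarithm,
\[
\log\frac{x'}y\ge(x'-y)\,\frac{\log(N/y)}{N-y}\ge(1-\log2)\,k\,\frac{x'-y}N .
\]
This proves \eqref{edge} in both cases.

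Write $c$ for the conductance of the edge. From \eqref{weak} and \eqref{edge} we get
\begin{equation}\label{level}
\alpha\,k\,e^k\,\pi\{n>0:f_n\ge e^k\}\lesssim\sum_{\text{edges}}c\ \frac{x\wedge e^k}{e^k}\ d(x\wedge e^k,y)\,\1_{\{y<e^k\}} .
\end{equation}

\emph{Summation over the levels.} Fix an edge, and sum its term in \eqref{level} over $k$. The levels $e^k\ge x$ give a geometric series, of sum $\lesssim c\,d(x,y)$. The levels $y<e^k<x$ give at most
\[
c\log\frac xy\sum_{y<e^k<x}(e^k-y)\lesssim c\,d(x,y),
\]
because $e^{k-1}-y\le(e^k-y)/e$. The negative states are treated in the same way, and $f_0\le1$. Thus
\begin{equation}\label{tail}
\sum_{k\ge1}k\,e^k\,\pi(f\ge e^k)\lesssim\cD(f)/\alpha .
\end{equation}

To conclude, note that $\Ent(f)\le\int\varphi(f)\,d\pi$ for every positive $f$, and that
\[
\varphi(z)\lesssim(\sqrt z-1)^2+\sum_{k\ge1}k\,e^k\,\1_{\{z\ge e^k\}} .
\]
By our normalization, either $f_0=1$ or $\|\sqrt f\|=1$. In both cases $\|\sqrt f-1\|\le2\|\sqrt f-\sqrt{f_0}\|$. So \eqref{bulk} and \eqref{tail} give $\Ent(f)\lesssim\cD(f)/\alpha$.
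\end{proof}

Proposition~\ref{nec}, and proposition~\ref{suf} with $\delta=1$, give $\alpha_0\asymp\alpha_*$. If the infimum in theorem~\ref{mlsi} is positive, proposition~\ref{suf} with $\alpha=1$ gives $\alpha_0>0$. Conversely, let $\alpha_0>0$. Apply proposition~\ref{nec} with $\alpha=\min(1,\alpha_0/8)$, and note that $C_n(1)\ge C_n(\alpha)$. Theorem~\ref{mlsi} is proved.

\begin{rem}
If $\log(1+y)$ is replaced by $y/(1+y)$, the recursion becomes $1/C_{n+1}=1/C_n+1/c_n$. The criterion is then Miclo's criterion \cite{Mi} for the ordinary logarithmic Sobolev inequality. The two laws differ significantly only when $C_n$ is much larger than $c_n$. For the $M/M/\infty$ queue, the logarithmic law gives $C_{n+1}\asymp c_n\log n$ for large $n$, whereas the usual law gives $C_{n+1}\asymp c_n$. Since $p_{n+1}\log(1/p_{n+1})\asymp c_n\log n$, this accounts for the known fact that only the modified inequality holds.
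\end{rem}

\section{The exact rate}\label{sec:rate}

We return to a general reversible process. The quantity $\Theta_\beta(t)$ of \eqref{defTheta} is nondecreasing in $\beta$. Put
\[
\Theta(t)=\lim_{\beta\downarrow0}\Theta_\beta(t),\qquad
\vartheta=\liminf_{t\to\infty}\Big(-\frac1t\log\Theta(t)\Big),\qquad
\rho=-\lim_{t\to\infty}\frac1t\log\eta(t).
\]
The last limit exists by submultiplicativity.

\begin{theo}\label{rate}
$\rho=\min(2\lambda,\vartheta)$.
\end{theo}

\begin{proof}
Let $0<\pi(A)\le\pi(B)\le\beta$. Apply the inequality $\pi(fg)\le\Ent(f)+\log\pi(e^g)$ to $f=P_t\1_A/\pi(A)$ and $g=\log(1/\pi(B))\1_B$. With \eqref{stay}, it gives
\begin{equation}\label{dual}
\P_{\pi_A}(\tau_B\ge t)\,\log\frac1{\pi(B)}\le\Ent\Big(\frac{P_t\1_A}{\pi(A)}\Big)+\log2 .
\end{equation}
Divide by $\log(1/\pi(A))$, which is the entropy of $\1_A/\pi(A)$, and let $\beta\to0$. We get $\Theta(t)\le\eta(t)$. Together with \eqref{linear}, this shows that $\rho\le\min(2\lambda,\vartheta)$.

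For the converse we may assume $\vartheta>0$. Let $0<\gamma<\vartheta$. For every large $t$ there is $\beta$ such that $\Theta_\beta(t)\le\theta:=e^{-\gamma t}\le1/2$. Letting $n\to\infty$ in proposition~\ref{contract}, we obtain
\[
\rho\ge\min\Big(2\lambda,\ \gamma-\frac{\log(110\,\gamma t)}t\Big).
\]
Now let $t\to\infty$, and then $\gamma\uparrow\vartheta$.
\end{proof}

On a finite space $\vartheta=\infty$, and we recover $\rho=2\lambda$. In general the theorem allows one to remove additive errors from entropy estimates, with no loss in the rate other than the unavoidable bound $2\lambda$.

\begin{cor}
Suppose that $\Ent(P_tf)\le Ce^{-\gamma t}\Ent(f)+K(t)$ for all probability densities $f$ and all $t$, where $K(t)<\infty$ is arbitrary. Then $\rho\ge\min(2\lambda,\gamma)$.
\end{cor}

\begin{proof}
By \eqref{dual}, $\Theta_\beta(t)\le Ce^{-\gamma t}+(K(t)+\log2)/\log(1/\beta)$. Hence $\vartheta\ge\gamma$.
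\end{proof}

We close by gathering the results in one statement.

\begin{theo}
For every reversible Markov process,
\[
\tent\asymp\sup\{\E_{\pi_A}\tau_B:\ 0<\pi(B)\le1/2,\ \pi(A)\ge\pi(B)^2\}
\qquad\text{and}\qquad\rho=\min(2\lambda,\vartheta).
\]
For linear diffusions and birth--death processes, $\tent\asymp D^+\vee D^-$. For birth--death processes, the modified logarithmic Sobolev constant satisfies $\alpha_0\asymp\alpha_*$.
\end{theo}

\end{document}
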